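\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\ev}{{\rm even}}
\newcommand{\od}{{\rm odd}}
\DeclareMathOperator{\dist}{dist}

\title{Analyticity and codimension two estimates for the\\ singular set in the obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

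\begin{abstract}
By a theorem of Franceschini and Zato\'n, the singular set of the classical obstacle problem is the union of a closed set $\Sigma^\infty$, locally covered by a $C^\infty$ hypersurface, and an exceptional set of dimension at most $n-2$. We prove that the exceptional set is $(n-2)$-rectifiable, with locally finite measure away from $\Sigma^\infty$. When the right hand side is analytic, we prove that $\Sigma^\infty$ is itself an analytic hypersurface, isolated from the rest of the contact set, and that the remaining singular points have locally finite $\HH^{n-2}$ measure in the whole domain. This extends to every dimension a dichotomy proved by Sakai in the plane. In particular, if the obstacle is analytic and the contact set is compact, the entire singular set has finite $\HH^{n-2}$ measure.
\end{abstract}

\section{Introduction}
\subsection{The classical obstacle problem}
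Let an elastic membrane rest on a strictly superharmonic obstacle. Its height $u$ above the obstacle is a $C^{1,1}_{\rm loc}$ solution of
\begin{equation}\label{eq:obst}
\Delta u=f\chi_{\{u>0\}},\qquad u\ge0\qquad\text{in }B_1\subset\R^n,
\end{equation}
where $f>0$ is minus the Laplacian of the obstacle. Caffarelli \cite{C77,C98} divided the free boundary $\de\{u>0\}$ into regular points, where the contact set $\{u=0\}$ has density $1/2$, and singular points, where it has density $0$. The regular points form a hypersurface, which is smooth or analytic if $f$ is \cite{KN}. This paper concerns the set $\Sigma$ of singular points.

\subsection{The singular set: examples and earlier work}
Already for $f\equiv1$, the solutions $x_n^2/2$ and $(x_1^2+x_n^2)/4$ have singular sets of dimension $n-1$ and $n-2$. For smooth $f$ the behaviour can be much worse. Consider
\begin{equation}\label{eq:example}
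u(x)=\tfrac12x_n^2+c\,e^{-1/x_1^2}\sin^2(\pi/x_1),\qquad c>0\text{ small},
\end{equation}
which solves \eqref{eq:obst} with $f:=\Delta u$. Its singular set consists of infinitely many $(n-2)$-dimensional discs accumulating on $\{x_1=x_n=0\}$. Schaeffer \cite{Sch} gave examples with infinitely many cusps. The main positive results are the following.
\begin{itemize}
\item At $x\in\Sigma$ the solution blows up to a quadratic polynomial $p_{2,x}$. The stratum $\Sigma_m:=\{x\in\Sigma:\dim\{p_{2,x}=0\}=m\}$ lies locally in a $C^1$ manifold of dimension $m$ \cite{C98,Mon}.
\item Figalli and Serra \cite{FS} improved the covering to $C^{1,1}$ outside a set of dimension $n-2$; see also Savin and Yu \cite{SY}. Figalli, Ros-Oton and Serra \cite{FRS} expanded $u$ up to order $5-\eps$ outside such a set.
\item Franceschini and Zato\'n \cite[Theorem 1.1]{FZ} reached all orders. They found a closed set $\Sigma^\infty\subset\Sigma_{n-1}$, locally contained in a $C^\infty$ hypersurface, at whose points $u$ has a formal Taylor series. They proved that $\dim_\HH(\Sigma\setminus\Sigma^\infty)\le n-2$, and that this set is countable if $n=2$. In his work on generic regularity in $\R^5$, Kim \cite{Kim} covers some pieces of $\Sigma\setminus\Sigma^\infty$, of frequency three and four, by countably many Lipschitz graphs.
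\item For $n=2$ and analytic $f$, Sakai \cite{Sak91,Sak93} proved that a singular point is either isolated in $\Sigma$, or has a neighbourhood in which the contact set is an analytic arc. His proof uses one complex variable, as does the recent approach of Ferreri, Spolaor and Velichkov \cite{FSV}.
\end{itemize}
For $n\ge3$ these results do not exclude, even when $f\equiv1$, that $\Sigma^\infty$ is a Cantor set of positive $\HH^{n-1}$ measure on which the regular part accumulates. Ruling this out is a unique continuation problem at branch points. To our knowledge it was open in every dimension $n\geq 3$; compare the discussion in \cite[Section 1]{FSV}.

\subsection{Main results}
Throughout, $\Sigma^\infty$ is the set of \cite{FZ}; the properties we use are recalled in Theorem \ref{thm:FZ}. Our first result strengthens the dimension bound of \cite{FZ} under the same hypotheses.

\begin{theorem}\label{thm:smooth}
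Let $n\ge2$, let $f\in C^\infty(B_1)$ be positive, and let $u$ solve \eqref{eq:obst}. Then:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\Sigma\setminus\Sigma^\infty$ is countably $(n-2)$-rectifiable;
\item for every compact set $\mathcal K\subset B_1\setminus\Sigma^\infty$ there is $C$ such that
\[
\big|\{\dist(\cdot,\Sigma\cap\mathcal K)<\rho\}\big|\le C\rho^2\qquad\text{for all }\rho\in(0,1).
\]
In particular $\HH^{n-2}(\Sigma\cap\mathcal K)<\infty$, and $\Sigma\setminus\Sigma^\infty$ is discrete if $n=2$.
\end{enumerate}
\end{theorem}

By \eqref{eq:example}, one cannot allow $\mathcal K$ to meet $\Sigma^\infty$ in (ii). For analytic data the restriction disappears, because the formal series of \cite{FZ} converges to $u$.

\begin{theorem}\label{thm:analytic}
Assume in addition that $f$ is real analytic. Then:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\Sigma^\infty$ is empty or a real analytic hypersurface without boundary. Each of its points has a neighbourhood in which $u$ is real analytic and $\{u=0\}=\Sigma^\infty$;
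\item $\Sigma\setminus\Sigma^\infty$ is closed in $B_1$, is countably $(n-2)$-rectifiable, and has locally finite $\HH^{n-2}$ measure and upper Minkowski content in $B_1$.
\end{enumerate}
\end{theorem}

The examples above show that both alternatives occur, that the exponent $n-2$ is optimal, and that the theorem fails for $f\in C^\infty$. In the usual variational setting the boundary datum lies strictly above the obstacle, and then the first alternative is impossible.

\begin{corollary}\label{cor:compact}
If $f$ is real analytic and $\{u=0\}$ is compact in $B_1$, then $\Sigma^\infty=\emptyset$. Hence $\Sigma$ is countably $(n-2)$-rectifiable and $\HH^{n-2}(\Sigma)<\infty$.
\end{corollary}

The constants in these statements depend on $u$. We do not classify the shapes of the contact set near $\Sigma\setminus\Sigma^\infty$, as Sakai does in the plane.

\subsection{On the proofs}
\subsubsection{A frequency for the even part}
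As in \cite{FRS,FZ}, we compare $u$ with squares $A^2/2$ of polynomials, but we choose $A$ anew in each ball. A barrier argument shows that the normalized remainder is within $O(r^\alpha)$ of an exact solution of the Signorini problem. (For the flat Ansatz, comparisons of this type appear in \cite{SY,Kim}.) Changing $A$ affects essentially only the odd part of that solution. The doubling index of the even part is therefore an almost monotone quantity, defined consistently at all nearby singular points. We then apply the method of Naber and Valtorta \cite{NV}, which was used for the Signorini problem by Focardi and Spadaro \cite{FoSp}. Our covering argument is modelled on \cite{DMSV}.

\subsubsection{Moments of the contact set}
For analytic $f$, the solution is an analytic function plus the Newtonian potential of the positive measure $\mu=f\chi_{\{u=0\}}\,dx$. The moment $\int|y|^{2-n-m}d\mu$ controls the Taylor polynomial of degree $m$ of $u$. That polynomial determines an analytic hypersurface, which plays the role of Almgren's center manifold. At a point of $\Sigma^\infty$, the restriction of $u$ to this hypersurface vanishes to order $2m$.

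The key observation is that the Taylor coefficient of order $2m-2$ of the spherical mean of this restriction is, up to a harmless term, the integral of a \emph{positive} kernel against $\mu$. As in Pringsheim's theorem on power series, positivity prevents cancellation. We obtain a bound on the moment of order $2m-2$, in a slightly smaller ball.

\subsubsection{Unique continuation}
Iterating at a point of $\Sigma^\infty$, we find that the contact set decays faster than $\exp(-r^{-a})$ for every $a$. The same estimate, used in small balls with moving centers, propagates smallness. It shows that such fast decay is possible only if $\mu$ vanishes near the point.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the results we quote. Sections \ref{sec:approx}--\ref{sec:size} prove Theorem \ref{thm:smooth}. Sections \ref{sec:moments} and \ref{sec:geometry}, which can be read independently, prove the unique continuation property and deduce Theorem \ref{thm:analytic} and Corollary \ref{cor:compact}. The positivity of the kernel is proved in Appendix \ref{app:kernel}.

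\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $x=(x',x_n)$, $L=\{x_n=0\}$, and $B'_r$ for balls in $\R^{n-1}$. The norm $\|\cdot\|$ is the supremum norm on $B_1$. We set
\[
u_{x,r}(z):=\frac{u(x+rz)}{f(x)r^2},\qquad f_{x,r}(z):=\frac{f(x+rz)}{f(x)},\qquad p_\nu(z):=\frac{(\nu\cdot z)^2}2,\qquad p:=p_{e_n}.
\]
Let $\mathbf P$ be the set of non-negative $2$-homogeneous polynomials with Laplacian $1$. Our statements are local, so after a translation and a dilation we may assume that $f$ is smooth and positive up to $\de B_1$. In Sections \ref{sec:approx}--\ref{sec:size} constants may depend on $n,u,f$.

\subsection{Known results}
The set $\Sigma$ is closed in $B_1$. As $r\downarrow0$ we have $u_{x,r}\to p_{2,x}\in\mathbf P$ locally uniformly, and uniformly for $x$ in compact subsets of $\Sigma$. Near a point of $\Sigma\setminus\Sigma_{n-1}$, the whole of $\Sigma$ lies in a $C^1$ manifold of dimension $n-2$. See \cite[Theorem 8]{C98} and \cite[Appendix A]{FZ}. Monneau's formula \cite{Mon}, together with the $L^2$--$L^\infty$ estimate, gives \cite[Lemmas A.4 and A.5]{FZ}
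\begin{equation}\label{eq:monneau}
\|u_{x,\rho}-P\|\le C\big(\|u_{x,r}-P\|+r^{1/2}\big)\qquad\text{for }x\in\Sigma\cap B_{3/4},\ P\in\mathbf P,\ 0<\rho\le r\le\tfrac18 .
\end{equation}

\begin{theorem}[\cite{FZ}]\label{thm:FZ}
The set $\Sigma^\infty\subset\Sigma_{n-1}$ is closed in $B_1$. Suppose that $0\in\Sigma_{n-1}$, $f(0)=1$ and $p_{2,0}=p$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $0\in\Sigma^\infty$, then for every $k$ there is a polynomial $A=x_n+O(|x|^2)$ with $u=A^2/2+O(|x|^k)$.
\item If $0\notin\Sigma^\infty$, there are an integer $k\ge2$, a polynomial $A_*=x_n+O(|x|^2)$ of degree at most $k$ with $\Delta(A_*^2/2)=f+O(|x|^k)$, and sequences $\varrho_\ell\downarrow0$ and $e_\ell\to0$ with $e_\ell\ge\varrho_\ell^{k-1/2}$, such that
\[
\frac{(u-A_*^2/2)(\varrho_\ell\,\cdot)}{\varrho_\ell^2e_\ell}\to q_*\qquad\text{locally uniformly.}
\]
Here $q_*$ is a homogeneous solution of the Signorini problem, of degree $\lambda\le k+1$, whose even part is not zero.
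\end{enumerate}
\end{theorem}
In the numbering of the first arXiv version of \cite{FZ}, part (a) follows from Definition 5.1. Part (b) is Remark 5.2, Proposition 5.9 and the trichotomy at the beginning of Section 6. Properties (a) and (b) persist if we add variables on which $u$ does not depend, so we are free to increase $n$.

For a measure $\mm$ and an integer $1\le d<n$, let
\[
\beta_\mm(y,t)^2:=\inf_V\ t^{-d-2}\int_{B_t(y)}\dist(z,V)^2\,d\mm(z),
\]
where $V$ ranges over affine $d$-planes.

\begin{theorem}[{\cite[Theorem 3.4]{NV}, \cite[Corollary 1.3]{AT}}]\label{thm:GMT}\leavevmode
\begin{enumerate}[label={\upshape(\alph*)}]
\item There are dimensional $\eps_R,C_R>0$ as follows. Let $B_{\rho_y}(y)\subset B_2$ be finitely many disjoint balls and $\mm=\sum\rho_y^d\delta_y$. If $\int_{B_r(x)}\int_0^r\beta_\mm(y,t)^2\frac{dt}t\,d\mm(y)\le\eps_Rr^d$ for all $B_r(x)\subset B_2$, then $\mm(B_1)\le C_R$.
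\item Let $\mm$ be the restriction of $\HH^d$ to a Borel set of finite measure. If $\int_0^1\beta_\mm(y,t)^2\frac{dt}t<\infty$ for $\mm$-a.e.\ $y$, then the set is countably $d$-rectifiable.
\end{enumerate}
\end{theorem}

\subsection{The Signorini problem}
A continuous function $W$ solves the Signorini problem if $\Delta W\le0$, $W\ge0$ on $L$, and $\Delta W=0$ outside $L\cap\{W=0\}$. Solutions satisfy interior $C^{1,1/2}$ estimates on each side of $L$ \cite{AC}, and bounded families are compact. The odd part $W^\od$ with respect to $L$ is harmonic, and the even part $W^\ev$ is again a solution.

Let $w\not\equiv0$ be an even solution. We call $0$ a \emph{critical point} if $w$ and its one-sided gradient vanish there. Set
\[
h(w,\rho):=\Big(\fint_{\de B_\rho}w^2\Big)^{1/2},\qquad\phi(w,\rho):=\frac{\rho\,\de_\rho h}{h},\qquad\NN(w,\rho):=\log_2\frac{h(w,2\rho)}{h(w,\rho)}.
\]
Since $w^2$ is subharmonic, $\sup_{B_\rho}|w|\le Ch(w,2\rho)$ and $\NN\ge0$. Almgren's formula \cite{ACS} reads
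\begin{equation}\label{eq:almgren}
\de_\rho\phi=\frac2{\rho h^2}\fint_{\de B_\rho}(z\cdot\nabla w-\phi w)^2.
\end{equation}
Hence $\NN(w,\cdot)$ is non-decreasing and $\phi(w,\rho)\le\NN(w,\rho)\le\phi(w,2\rho)$.

Finally, suppose that $|w|\le C_0|z|^2$ in $B_{1/2}$, so that $\phi(w,0^+)\ge2$. By the uniqueness and non-degeneracy of quadratic blow-ups \cite{GP} and the frequency gap above $2$ \cite{CSV}, one of the following holds:
\begin{equation}\label{eq:gap}
|w|\le CC_0|z|^{2+\alpha_\circ}\ \text{ in }B_{1/4},\qquad\text{or}\qquad w=q+o(|z|^2).
\end{equation}
Here $C,\alpha_\circ>0$ are dimensional, and $q\not\equiv0$ is an even, harmonic, $2$-homogeneous polynomial with $q\ge0$ on $L$.

\section{Approximation by solutions of the Signorini problem}\label{sec:approx}
\subsection{Comparison estimates}
\begin{lemma}\label{lem:approx}
There are dimensional $\eps_0,C>0$ as follows. Let $u$ solve \eqref{eq:obst}, let $0<E\le\eps\le\eps_0$, and let $A$ be a polynomial with
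\[
\|A-z_n\|_{C^2(B_1)}\le\eps,\qquad\|u-A^2/2\|\le E,\qquad\|\Delta(A^2/2)-f\|\le\eps E.
\]
Set $v:=(u-A^2/2)/E$. Then $|A|\le CE$ on $\{u=0\}\cap B_{3/4}$, and there is a solution $W$ of the Signorini problem in $B_{3/4}$ with $|v-W|\le C\eps$.
\end{lemma}
\begin{proof}
We have $|v|\le1$, $\Delta v\le\eps$, and $v\ge0$ on $\{A=0\}$. Also $|\Delta v|\le\eps$ in $\{u>0\}$.

Let $y\in\overline{B_{3/4}}$ with $0<A(y)<1/8$. In $\{0<A<1/8,\ |z'-y'|<1/8\}$ consider
\[
\psi:=-64|z'-y'|^2+100nA^2-100nA.
\]
For $\eps_0$ small, $\Delta\psi\ge1$ in this set and $\psi\le v$ on its boundary. Thus $v(y)\ge-100nA(y)$. The side $A<0$ is symmetric, and the region $|A|\ge1/8$ is trivial, so $v\ge-C|A|$ in $\overline{B_{3/4}}$. At a contact point $v=-A^2/(2E)$, and we get $|A|\le CE$.

For $C_1$ large, $\bar v:=v+C_1\eps(2-|z|^2)$ is superharmonic and $\bar v\ge-C|z_n|$ in $\overline{B_{3/4}}$. Let $W$ solve the Signorini problem in $B_{3/4}$ with boundary values $\bar v$. Since $W$ is the least supersolution, $W\le\bar v$. The minimum principle in each half ball gives $W\ge-C|z_n|$. On $\{u=0\}$ we have $|z_n|\le C\eps$ and $v\le0$, so $v-W\le C\eps$ there. Moreover $v\le W$ on $\de B_{3/4}$, and $\Delta(v-W)\ge-\eps$ in $\{u>0\}$. The maximum principle gives $v-W\le C\eps$.
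\end{proof}

The barrier in the next proof is taken from \cite[Lemma 6.3]{FZ}.

\begin{lemma}\label{lem:critical}
Let $x_j\in\Sigma\cap B_{1/2}$ and $r_j\to0$. Suppose that, after rotations, $u_j:=u_{x_j,r_j}$ satisfies the hypotheses of Lemma \ref{lem:approx} with $A_j$, $E_j$ and $\eps_j\to0$, and that $v_j\to W$ locally uniformly. Then $0$ is a critical point of $W^\ev$.
\end{lemma}
\begin{proof}
Since $|A_j(0)|\le CE_j$, we have $W(0)=0$. Since $W\ge0$ on $L$, the tangential gradient vanishes at $0$. Thus $W=bz_n-m|z_n|+o(|z|)$ with $m\ge0$, and we must show that $m=0$.

If $m>0$, then $W=0$ on $L$ near $0$. So there is $\rho<m$ such that $W-tz_n\le-m|z_n|/2$ in $\overline{B_\rho}$, for both values $t=b\pm m/4$. Let $\tilde A_j:=A_j+tE_j$, and let $\xi_j\to0$ be any points with $\tilde A_j(\xi_j)=0$. Set
\[
\psi_j:=(1-E_j)\frac{\tilde A_j^2}2+\frac{E_j}{4n}|z'-\xi_j'|^2\ge0 .
\]
For large $j$ we have $\Delta\psi_j<f_{x_j,r_j}$ in $B_\rho$, and on $\de B_\rho$
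\[
\frac{\psi_j-u_j}{E_j}\ge\frac{m|z_n|}2-\frac{z_n^2}2+\frac{|z'|^2}{4n}-o(1)>0 .
\]
The function $u_j-\psi_j$ is subharmonic where it is positive. Hence $u_j\le\psi_j$, and $u_j(\xi_j)=0$.

A subsequence of $u_{x_j,r_jE_j}$ converges to an element of $\mathbf P$. By the above, this limit vanishes on two distinct parallel hyperplanes, one for each $t$. This is impossible.
\end{proof}

\subsection{Flatness away from the lower strata}
For $x\in\Sigma\cap B_{1/2}$, let $s(x)$ be the supremum of the radii $\rho\in[0,1/4]$ for which there is a linear $2$-plane $\Pi$ with
\[
|\pi_\Pi(y-\bar y)|\le\tfrac12|y-\bar y|\qquad\text{for all }y,\bar y\in\Sigma\cap B_\rho(x).
\]
The function $s$ is $1$-Lipschitz. For $\rho<s(x)$, the set $\Sigma\cap B_\rho(x)$ lies in a $1$-Lipschitz graph of dimension $n-2$. Above the scale $s(x)$ the solution is flat, by a dichotomy in the spirit of \cite{SY}.

\begin{lemma}\label{lem:flat}
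Let $0\in\Sigma_{n-1}$ and $s(0)=0$. There are $\alpha\in(0,1/4]$ and $r_*>0$ such that $\min_{|\nu|=1}\|u_{x,r}-p_\nu\|\le r^{2\alpha}$ whenever
\begin{equation}\label{eq:adm}
x\in\Sigma\cap B_{r_*},\qquad0<r\le r_*,\qquad r\ge s(x)^{1+\alpha}.
\end{equation}
\end{lemma}
\begin{proof}
Put $e(x,r):=\min_\nu\|u_{x,r}-p_\nu\|+r^{1/4}$. We claim that there are $\theta,\eps_1,\rho_0>0$ such that
\begin{equation}\label{eq:dichotomy}
e(x,r)\le\eps_1\quad\Longrightarrow\quad e(x,\theta r)\le e(x,r)/2\ \text{ or }\ s(x)\ge\rho_0r.
\end{equation}

\textbf{Step 1: blow-up.} Fix $\theta\le2^{-8}$ small. If no $\eps_1,\rho_0$ work, there are $x_j,r_j$ with $e_j:=e(x_j,r_j)\to0$, $s(x_j)/r_j\to0$ and $e(x_j,\theta r_j)>e_j/2$. Let $u_j:=u_{x_j,r_j}$. By Lemma \ref{lem:approx} with $A=z_n$, up to rotations and a subsequence, $(u_j-p)/e_j\to W$, a solution of the Signorini problem. By \eqref{eq:monneau}, $|W|\le C|z|^2$. Hence $W^\od=z_n(a\cdot z')+O(|z|^3)$, and after further rotations of size $O(e_j)$ we may assume $a=0$.

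If $W^\ev$ satisfies the first alternative in \eqref{eq:gap}, then $e(x_j,\theta r_j)\le(C\theta^{\alpha_\circ}+C\theta+\frac14+o(1))e_j$. This is a contradiction if $\theta$ was chosen small. So $W=q+o(|z|^2)$ with $q$ as in \eqref{eq:gap}. For large $j$, the polynomial $P_j:=p+e_jq$ belongs to $\mathbf P$, and $D^2P_j$ has two eigenvalues larger than $c_qe_j$, where $c_q>0$.

\textbf{Step 2: proof of \eqref{eq:dichotomy}.} Given $\eta>0$ small, choose $\rho_1$ with $|W-q|\le\eta\rho_1^2$ in $B_{2\rho_1}$, and set $\rho:=\eta\rho_1$. By \eqref{eq:monneau} and Lemma \ref{lem:approx} at scale $2\rho$, every singular point $y\in B_\rho$ of $u_j$ satisfies $|y_n|\le C\rho e_j$. Therefore $|\nabla P_j(y)|\le C\rho e_j$ and $P_j(y)\le C\rho^2e_j$. It follows that $|u_j(y+\cdot)-P_j|\le C\eta e_j\rho_1^2$ in $B_{\rho_1}$ for large $j$. Since $r_j^{1/2}=o(e_j)$, estimate \eqref{eq:monneau} upgrades this to
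\[
|u_j(y+z)-P_j(z)|\le C\eta e_j|z|^2\qquad\text{for }|z|\le\rho_1.
\]
Comparing these expansions at two singular points $y,\bar y\in B_\rho$ gives $|D^2P_j(y-\bar y)|\le C\eta e_j|y-\bar y|$. For $\eta\ll c_q$ this means $s(x_j)\ge\rho r_j$, a contradiction.

\textbf{Step 3: iteration.} Fix $r_1$ with $e(x,r_1)\le\eps_1$ for all $x\in\Sigma$ near $0$. Iterating \eqref{eq:dichotomy} gives $e(x,r)\le Cr^{6\alpha}$ for $s(x)\le r\le r_1$ and some $\alpha\in(0,1/4]$. If $s(x)^{1+\alpha}\le r\le s(x)$, then
\[
e(x,r)\le(s(x)/r)^2e(x,s(x))\le Cs(x)^{4\alpha}\le Cr^{3\alpha}.
\]
The lemma follows for $r_*$ small.
\end{proof}

\section{Monotonicity of the frequency of the even part}\label{sec:freq}
In this section and in Sections \ref{sec:pinch} and \ref{sec:cover} we assume that $n\ge3$, that we are in case (b) of Theorem \ref{thm:FZ}, and that $s(0)=0$. We set $K:=k+2$ and $\Lambda:=\lambda+1\le K$. A pair $(x,r)$ is \emph{admissible} if it satisfies \eqref{eq:adm}. We decrease $r_*$ whenever needed.

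We use two facts about polynomials of bounded degree. First, $\|PQ\|\ge c\|P\|\|Q\|$, by compactness. Second, $R\mapsto\Delta(z_n^2R)$ is a bijection of the homogeneous polynomials of each degree, because a harmonic function with zero Cauchy data on $L$ vanishes \cite[Lemma 3.1]{FZ}.

\subsection{The excess}
For admissible $(x,r)$ define
\[
E(x,r):=r^K+\min_{\deg A\le K+1}\Big\{\|u_{x,r}-A^2/2\|+r^{-\alpha}\|\Delta(A^2/2)-f_{x,r}\|\Big\},
\]
and fix a minimizer $A_{x,r}$. Lemma \ref{lem:flat} gives $E(x,r)\le Cr^{2\alpha}$ and $\|A_{x,r}^2-(\nu\cdot z)^2\|\le Cr^{2\alpha}$ for some unit vector $\nu$. Factoring the difference, and choosing the sign of $\nu$, we get $\|A_{x,r}-\nu\cdot z\|_{C^2(B_1)}\le r^\alpha$.

So Lemma \ref{lem:approx} applies with $\eps=r^\alpha$ and $E=E(x,r)$. Let $W_{x,r}$ be the resulting solution of the Signorini problem on the hyperplane $\nu^\perp$, where $\nu=\nu_{x,r}$. Let $w_{x,r}$ be its even part. Both functions are bounded by $2$.

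\begin{lemma}\label{lem:change}
Let $(y,\rho)$ be admissible, $\rho^\alpha\le\eps$ and $E(y,\rho)\le E\le\eps$, with $\eps$ small. Let $A$ have degree at most $K+1$ and satisfy
\[
\|A-z_n\|\le\eps,\qquad\|u_{y,\rho}-A^2/2\|\le E,\qquad\|\Delta(A^2/2)-f_{y,\rho}\|\le\eps E.
\]
Then $\big|(u_{y,\rho}-A^2/2)^\ev-E(y,\rho)w_{y,\rho}\big|\le C\eps E$ in $\overline{B_{1/2}}$.
\end{lemma}
\begin{proof}
We have $\|A^2-A_{y,\rho}^2\|\le4E$. After possibly changing the signs of $A_{y,\rho}$ and $\nu_{y,\rho}$, it follows that $a:=A-A_{y,\rho}=O(E)$ and $\nu_{y,\rho}=e_n+O(\eps)$. Hence $(A^2-A_{y,\rho}^2)/2=z_na+O(\eps E)$ as polynomials, and $\Delta(z_na)=O(\eps E)$. The even part of $z_na$ is divisible by $z_n^2$, so it is $O(\eps E)$. Finally, $W_{y,\rho}$ is Lipschitz, and the reflections across $L$ and $\nu_{y,\rho}^\perp$ differ by $O(\eps)$.
\end{proof}

\begin{corollary}\label{cor:compat}
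Let $(x,r)$ and $(y,tr)$ be admissible, with $B_{tr}(y)\subset B_{r/2}(x)$ and $r$ small depending on $t$. Let $\xi$ be the projection of $(y-x)/r$ onto $\nu_{x,r}^\perp$, and set $\gamma:=t^2E(y,tr)/E(x,r)$. Then $|\xi-(y-x)/r|\le Cr^\alpha$, $\gamma\le C_t$, and
\[
|w_{x,r}(\xi+tz)-\gamma w_{y,tr}(z)|\le C_tr^\alpha\qquad\text{for }|z|\le1/2.
\]
\end{corollary}
\begin{proof}
The first bound follows from Lemma \ref{lem:approx}, because $y$ is a contact point. The polynomial $A(z):=t^{-1}(f(x)/f(y))^{1/2}A_{x,r}(\frac{y-x}r+tz)$ is a competitor for $E(y,tr)$, which gives $\gamma\le C_t$. Now apply Lemma \ref{lem:change} to $A$, in coordinates where $\nu_{x,r}=e_n$, with $E=C_tE(x,r)$ and $\eps=C_tr^\alpha$.
\end{proof}

\begin{lemma}\label{lem:decay}
If $\theta\le1/4$ and $(x,r)$, $(x,\theta r)$ are admissible, then
\[
\theta^2E(x,\theta r)\le E(x,r)\Big(\sup_{B_\theta}|w_{x,r}|+C\theta^{K+2}+Cr^\alpha\Big),
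\]
with $C$ independent of $\theta$.
\end{lemma}
\begin{proof}
Take $\nu_{x,r}=e_n$, and write $E=E(x,r)$, $\eps=r^\alpha$. The Taylor polynomial of degree $K+2$ of $W_{x,r}^\od$ is harmonic and has the form $z_na$, with $\|a\|\le C$. Set $A_1:=A_{x,r}+Ea$, so that $A_1^2/2=A_{x,r}^2/2+Ez_na+O(\eps E)$ as polynomials.

Let $T$ be the Taylor polynomial of degree $K$ of $f_{x,r}$. Since $E\ge r^K$, we have $|f_{x,r}-T|\le\eps E|z|^{K+1}$. So the polynomial $\Delta(A_1^2/2)-T$ is $O(\eps E)$. Choose $R=O(\eps E)$, of degree at most $K$, such that $\Delta(z_n^2R)$ cancels its terms of degree at most $K$. Then $A_2:=A_1+z_nR$ satisfies $A_2^2/2=A_1^2/2+z_n^2R+O(\eps^2E)$. In $B_\theta$ we obtain
\[
|\Delta(A_2^2/2)-f_{x,r}|\le C\eps E(\theta^{K+1}+\eps),\qquad|u_{x,r}-A_2^2/2|\le E(|w_{x,r}|+C\theta^{K+3}+C\eps).
\]
Use $\theta^{-1}A_2(\theta\,\cdot)$ as a competitor for $E(x,\theta r)$.
\end{proof}

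\subsection{The frequency}
\begin{proposition}\label{prop:freq}
There are $\theta\in(0,2^{-6}]$, $c_1>0$, $r_0>0$ and a closed ball $B$ centered at $0$ with the following properties. Set $S:=\Sigma\cap B$ and $r_j:=\theta^jr_0$. For $x\in S$ the pair $(x,r_0)$ is admissible. Whenever $(x,r_j)$ is admissible,
\[
h(w_{x,r_j},\tfrac14)\ge c_1,\qquad\Theta_j(x):=\NN(w_{x,r_j},\tfrac14)+r_j^{\alpha/2}\le\Lambda,
\]
and, if $j\ge1$,
\[
\delta_j(x):=\Theta_{j-1}(x)-\Theta_j(x)\ge r_j^\alpha .
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: the initial scale.} The competitor $A_*(\varrho_\ell\,\cdot)/\varrho_\ell$ gives $E(0,\varrho_\ell)\le Ce_\ell$. Apply Lemma \ref{lem:change} to it, with $E=Ce_\ell$ and $\eps=C(e_\ell+\varrho_\ell^\alpha)$. We find that $e_\ell^{-1}E(0,\varrho_\ell)w_{0,\varrho_\ell}\to q_*^\ev$. Along a subsequence, therefore, $w_{0,\varrho_\ell}\to cq_*^\ev$ in $\overline{B_{1/2}}$ with $c>0$.

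Take $r_0:=\varrho_\ell/4$ and $B:=\overline{B_{\varrho_\ell^2}}$. Since $s(x)\le|x|$, the pairs $(x,r_0)$ are admissible. Corollary \ref{cor:compat} with $t=1/4$ shows that, as $\ell\to\infty$ and uniformly for $x\in S$, the number $h(w_{x,r_0},\frac14)$ stays above a positive constant and $\Theta_0(x)\to\lambda$. This settles $j=0$ for small $c_1$ and large $\ell$.

\textbf{Step 2: induction.} Assume the first two bounds at step $j$, and let $w:=w_{x,r_j}$. For dyadic $\rho\le1/4$, monotonicity of $\NN$ gives $h(w,\rho)\ge c_1\rho^\Lambda$. Choose $\theta$ dyadic and small depending on $c_1$, and then $\ell$ large. The last two terms in Lemma \ref{lem:decay} are then at most $c_1\theta^\Lambda$ each, and so
\[
\gamma:=\frac{\theta^2E(x,r_{j+1})}{E(x,r_j)}\le3\sup_{B_\theta}|w|\le C(n)8^\Lambda h(w,\theta/4).
\]
By Corollary \ref{cor:compat}, $\gamma w_{x,r_{j+1}}=w(\theta\,\cdot)+O(r_j^\alpha)$. Hence $h(w_{x,r_{j+1}},\frac14)\ge(2C(n)8^\Lambda)^{-1}$, and we may assume from the start that $c_1$ is below this number. Also
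\[
\NN(w_{x,r_{j+1}},\tfrac14)\le\NN(w,\theta/4)+Cr_j^\alpha\le\NN(w,\tfrac14)+Cr_j^\alpha .
\]
For $\ell$ large this gives $\delta_{j+1}(x)\ge r_{j+1}^\alpha$, and in particular $\Theta_{j+1}(x)\le\Lambda$.
\end{proof}

If $(x,r_j)$ is not admissible we set $\Theta_j(x):=\Theta_{j-1}(x)$ and $\delta_j(x):=0$. Thus $\Theta_j(x)\in[0,\Lambda]$ is non-increasing in $j$ for every $x\in S$.

\section{The size of \texorpdfstring{$\Sigma\setminus\Sigma^\infty$}{the exceptional set}}\label{sec:size}
In this section $d:=n-2$, and $j\ge j_0$ with $j_0$ large and fixed.

\subsection{Consequences of frequency pinching}\label{sec:pinch}
Let $x\in S$ with $s(x)\le r_{j-2}$, and let $w:=w_{x,r_{j-2}}$, in coordinates where $\nu_{x,r_{j-2}}=e_n$. For $y\in S\cap B_{5r_j}(x)$ the pair $(y,r_{j+1})$ is admissible. Let $\xi_y\in L$ be the projection of $(y-x)/r_{j-2}$, so that $|\xi_y|\le5\theta^2$.

Since $|w|\le2$ and $h(w,\frac14)\ge c_1$, compactness and unique continuation in the half ball give $h(w(\xi_y+\cdot),\theta^3/4)\ge c>0$. Corollary \ref{cor:compat} then yields
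\begin{equation}\label{eq:transfer}
\Theta_{j-2+i}(y)=\NN\big(w(\xi_y+\cdot),\theta^i/4\big)+r_{j-2+i}^{\alpha/2}+O(r_j^\alpha),\qquad i=1,2,3.
\end{equation}
The ball $O:=B_{\theta/32}(\theta e_n/8)$ lies in all the annuli $\{\theta^2/2<|z-\xi_y|<\theta/4\}$. By \eqref{eq:transfer} and $\delta_j(y)\ge r_j^\alpha$, the function $\phi(w(\xi_y+\cdot),\rho)$ varies by at most $C\delta_j(y)$ on $[\theta^2/2,\theta/4]$. Let $a_y$ be its value at $\theta/4$. Integrating \eqref{eq:almgren}, we get
\begin{equation}\label{eq:pinch}
\int_O|(z-\xi_y)\cdot\nabla w-a_yw|^2\le C\delta_j(y).
\end{equation}
By Lemma \ref{lem:critical}, any limit of such functions $w$ as $j\to\infty$ is a non-zero even solution with a critical point at $0$.

\begin{lemma}\label{lem:beta}
If $x\in S$ and $s(x)\le r_{j-2}$, there is a linear $d$-plane $V$ such that
\[
\dist(y-\bar y,V)^2\le Cr_j^2\big(\delta_j(y)+\delta_j(\bar y)\big)\qquad\text{for all }y,\bar y\in S\cap B_{r_j}(x).
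\]
\end{lemma}
\begin{proof}
Define $T_w\colon L\times\R\to L^2(O)$ by $T_w(\zeta,b):=\zeta\cdot\nabla w+bw$. If $w$ is a limit as above, then $T_w$ has rank at least $2$. Indeed, otherwise $\nabla_{z'}w=cw$ in the upper half ball for some $c\in\R^{n-1}$. Then $w=e^{c\cdot z'}\psi(z_n)$ with $\psi''+|c|^2\psi=0$ and $\psi(0)=\psi'(0)=0$, so $w\equiv0$.

By compactness, for $j\ge j_0$ the second largest singular value of $T_w$ is bounded below. So there is a subspace $\tilde V\subset L\times\R$ of dimension $n-2$ with $\|T_wX\|_{L^2(O)}\ge c\dist(X,\tilde V)$. By \eqref{eq:pinch},
\[
\|T_w(\xi_y-\xi_{\bar y},a_y-a_{\bar y})\|_{L^2(O)}^2\le C(\delta_j(y)+\delta_j(\bar y)).
\]
Let $V\subset L$ contain the projection of $\tilde V$. To conclude, recall that $|\xi_y-(y-x)/r_{j-2}|\le Cr_j^\alpha\le C\delta_j(y)$.
\end{proof}

\begin{lemma}\label{lem:span}
For all $\eta,\delta'>0$ there is $\delta>0$ as follows. Let $\Lambda'\in[0,\Lambda]$, and let $x\in S$ with $s(x)\le r_{j-2}$. Let $y_0,\dots,y_d\in S\cap B_{5r_j}(x)$, each at distance at least $\eta r_j$ from the affine span of the previous ones. If $\Theta_{j-1}(y_i)\le\Lambda'$ and $\Theta_j(y_i)\ge\Lambda'-\delta$ for all $i$, then $\Theta_{j+1}(x)\ge\Lambda'-\delta'$.
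\end{lemma}
\begin{proof}
Argue by contradiction with $\delta\to0$. Since $r_j^\alpha\le\delta_j(y_0)\le\delta$, we have $j\to\infty$. Pass to limits $w$, $\Lambda'$ and $\xi_0,\dots,\xi_d$; the points $\xi_i$ span an affine $d$-plane $V\subset L$. By \eqref{eq:transfer} and \eqref{eq:pinch}, $(z-\xi_i)\cdot\nabla w=\Lambda'w$ in $O$, hence in the upper half ball.

So $w$ is invariant along $V$ and homogeneous about it. In polar coordinates around $V$ it has the form $\rho^{\Lambda'}\psi(\vartheta)$, with $\psi''+\Lambda'^2\psi=0$ and $\psi\not\equiv0$. Such a function has no critical point in $L\setminus V$, so $0\in V$. Therefore $\NN(w,\cdot)\equiv\Lambda'$, and \eqref{eq:transfer} gives $\Theta_{j+1}(x)\to\Lambda'$, a contradiction.
\end{proof}

\subsection{The covering argument}\label{sec:cover}
\begin{proposition}\label{prop:cover}
For $j_0\le j\le N$, the intersection of $S$ with any ball of radius $r_j$ can be covered by $C(r_j/r_N)^d$ balls of radius $r_N$.
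\end{proposition}
\begin{proof}
Call $S'\subset S$ a \emph{$(j,\Lambda')$-set} if it lies in a ball of radius $r_j$ and $\Theta_{j-1}\le\Lambda'$ on $S'$. Let $\mathrm P(\Lambda')$ be the assertion that the covering bound holds for all $(j,\Lambda')$-sets, with $C$ independent of $j$ and $N$. It is vacuous for $\Lambda'<0$, and we need $\mathrm P(\Lambda)$. It suffices to find $\delta>0$ such that $\mathrm P(\Lambda'-\delta)$ implies $\mathrm P(\Lambda')$ for all $\Lambda'\in[0,\Lambda]$.

We will choose $\eta=\theta^J$ and $\delta'$ below, and we take $\delta$ from Lemma \ref{lem:span}. Fix $N$ and a $(j,\Lambda')$-set $S'$. For $y\in S'$ and $j\le i\le N$, call $(y,i)$ \emph{final} if $i=N$ or $s(y)>5r_i$. Call it \emph{bad} if
\[
F(y,i):=\{z\in S'\cap B_{5r_i}(y):\Theta_i(z)>\Lambda'-\delta\}
\]
lies within distance $\eta r_i$ of an affine $(d-1)$-plane. Let $i(y)$ be the first $i\ge j$ for which $(y,i)$ is final or bad, and put $\rho_y:=r_{i(y)}$. By Vitali's lemma there is a finite set $Y\subset S'$ such that the balls $B_{\rho_y}(y)$, $y\in Y$, are disjoint and the balls $B_{5\rho_y}(y)$ cover $S'$.

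\textbf{Step 1.} If $\delta'$ is small, independently of $\eta$, then $\sum_Y\rho_y^d\le C_0r_j^d$ with $C_0$ dimensional.

At most $C(n)$ points of $Y$ have $i(y)=j$; we discard them. For the others, $(y,i(y)-1)$ is neither final nor bad. Lemma \ref{lem:span} gives $\Theta_{i(y)}(y)\ge\Lambda'-\delta'$, and so
\begin{equation}\label{eq:drop}
\sum_{l=j}^{i(y)}\delta_l(y)\le\delta'.
\end{equation}
Let $\mm$ be the measure with mass $\rho_y^d$ at each of these points, and let $\mm_t$ be its restriction to $\{\rho_y\le t\}$. For $t\le r_j$ define $l=l(t)$ by $r_{l+1}<t\le r_l$. If $y$ is the only atom in $B_t(y)$, then $\beta_\mm(y,t)=0$. Otherwise, by disjointness, all atoms $z\in B_t(y)$ have $\rho_z<t$, and hence $i(z)>l$. In particular $s(y)\le5r_l$. Applying Lemma \ref{lem:beta}, with $\bar y$ an atom in $B_t(y)$ minimizing $\delta_l$, we get
\begin{equation}\label{eq:betam}
\beta_\mm(y,t)^2\le Ct^{-d}\int_{B_t(y)}\delta_{l(t)}\,d\mm_t .
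\end{equation}

We show by induction on dyadic $\tau\le r_j/2$ that $\mm_\tau(B_\tau(x))\le C_R\tau^d$ for all $x$. This is trivial for $\tau<r_N$. If it holds up to $\tau/2$, then a covering and the disjointness of the balls give $\mm_t(B_t(x))\le C(n)t^d$ for all $t\le4\tau$. For $r\le2\tau$, Fubini's theorem with \eqref{eq:betam} and \eqref{eq:drop} gives
\[
\int_{B_r(x)}\int_0^r\beta_\mm(y,t)^2\,\frac{dt}t\,d\mm(y)\le C\int_0^r\int_{B_{2r}(x)}\delta_{l(t)}\,d\mm_t\,\frac{dt}t\le C\delta'\mm_{2r}(B_{2r}(x))\le C\delta'r^d.
\]
For small $\delta'$, Theorem \ref{thm:GMT}(a) applies to the restriction of $\mm_\tau$ to any ball of radius $\tau$. This completes the induction. Since $\mm=\mm_{r_j/4}$, Step 1 follows.

\textbf{Step 2.} Let $\mathcal C<\infty$ be the best constant in $\mathrm P(\Lambda')$ for our fixed $N$ and all $j_0\le j\le N$. Let $y\in Y$ and $i=i(y)$. We count the balls of radius $r_N$ needed to cover $S'\cap B_{5r_i}(y)$.

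If $(y,i)$ is final or $i+J>N$, then $C_\eta(r_i/r_N)^d$ balls suffice, by the definition of $s$ or trivially. Otherwise $(y,i)$ is bad. The points outside $F(y,i)$ split into a bounded number of $(i+1,\Lambda'-\delta)$-sets, and $\mathrm P(\Lambda'-\delta)$ covers them with $C(r_i/r_N)^d$ balls. The set $F(y,i)$ splits into $C(n)\eta^{1-d}$ sets, each of which is an $(i+J,\Lambda')$-set. It therefore needs at most $C(n)\eta\,\mathcal C(r_i/r_N)^d$ balls.

Summing over $Y$, we obtain $\mathcal C\le C_0(C'+C(n)\eta\,\mathcal C)$, with $C'$ independent of $N$. Choose $\eta$ with $C_0C(n)\eta\le1/2$. Then $\mathcal C\le2C_0C'$, which proves $\mathrm P(\Lambda')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
Adding a variable if necessary, we may assume $n\ge3$. Since $\Sigma$ and $\Sigma^\infty$ are closed, it suffices to prove both conclusions near a given point of $\Sigma\setminus\Sigma^\infty$, say $0$. They are clear if $0\notin\Sigma_{n-1}$ or $s(0)>0$. In the remaining case Proposition \ref{prop:cover} gives (ii) for $S$, together with the bound $\HH^d(S\cap B_t(x))\le Ct^d$.

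The set $S\cap\{s>0\}$ is covered by countably many Lipschitz graphs. Let $\mm$ be the restriction of $\HH^d$ to the compact set $S_0:=S\cap\{s=0\}$. To avoid questions of measurability, let $\delta_l^*\le\delta_l$ be the lower semicontinuous envelope of $\delta_l$ on $S_0$. The inequality of Lemma \ref{lem:beta} persists on $S_0$ with $\delta_l^*$ in place of $\delta_l$. As in \eqref{eq:betam}, it gives $\beta_\mm(y,t)^2\le Ct^{-d}\int_{B_t(y)}\delta^*_{l(t)}\,d\mm$. Hence
\[
\int\int_0^{r_{j_0}}\beta_\mm(y,t)^2\,\frac{dt}t\,d\mm(y)\le C\int\sum_l\delta_l^*\,d\mm\le C\Lambda\,\mm(S_0)<\infty .
\]
By Theorem \ref{thm:GMT}(b), $S_0$ is rectifiable.\qed

\section{Moment estimates for analytic right hand sides}\label{sec:moments}
From now on $f$ is real analytic, and we assume that $n\ge4$ is even. Constants $C,c$ are dimensional unless a dependence is indicated. Let $\Gamma=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$, and set
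\[
\mu:=f\chi_{\{u=0\}}\,dx,\qquad\text{so that}\qquad\Delta u=f-\mu .
\]
If a positive measure $\mu'$ has density at most $2$ and mass at most $1$, then
\begin{equation}\label{eq:pot}
|\Gamma*\mu'|+|\nabla\Gamma*\mu'|\le C\mu'(\R^n)^{1/n}.
\end{equation}

\subsection{Complex extensions and a positive kernel}
Let $\BB_r\subset\C^n$ and $\BB'_r\subset\C^{n-1}$ be the open balls for the Lie norm
\[
|x+iy|_*:=\big(|x|^2+|y|^2+2|x\wedge y|\big)^{1/2}\ge|x+iy|.
\]
This is a complex norm extending the Euclidean norm. Every $j$-homogeneous polynomial satisfies $|P(z)|\le|z|_*^j\max_{\de B_1}|P|$; see \cite{Mor}.

We denote by $H_j$ the $j$-homogeneous Taylor term at $0$ of a function $H$. Suppose that $H$ is harmonic and bounded by $1$ in $B_1$, or holomorphic and bounded by $1$ in $\BB_1$, or equal to $\Gamma(\cdot-y)$ with $|y|=1$. The Gegenbauer expansion and Cauchy's estimates give
\begin{equation}\label{eq:taylor}
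|H_j|+|\nabla H_j|\le C(j+1)^{n+1}\qquad\text{on }\de B_1.
\end{equation}
In particular $H$ extends holomorphically to $\BB_1$, with bounds on each $\BB_{1-\delta}$.

The next lemma is proved in Appendix \ref{app:kernel}. Its point is that $\eps_\kappa$ does not depend on $l$.

\begin{lemma}\label{lem:kernel}
For every $\kappa\in(0,1/10)$ there is $\eps_\kappa>0$ as follows. Let $y'\in\R^{n-1}\setminus\{0\}$. Let $g$ be holomorphic in $\BB'_{e^{2\kappa}|y'|}$ and real at real points, with $|\nabla g|\le\eps_\kappa$. Then, for every even $l\ge2$, the coefficient of $\rho^l$ in the Taylor series at $0$ of
\[
\rho\mapsto\fint_{\mathbb S^{n-2}}\Gamma\big(\rho\omega-y',\,g(\rho\omega)-g(y')\big)\,d\omega
\]
is at least $c\,l^{-1}|y'|^{2-n-l}$.
\end{lemma}

\subsection{Doubling the order of the moments}
\begin{definition}
A solution $u$ in $B_1$ is \emph{$\eps$-flat} if the following conditions hold:
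\begin{itemize}
\item $\de_nu(0)=0$, $\|u-p\|\le\eps$ and $\mu(B_1)\le\eps$;
\item $f\le2$, and $f=\Delta\Phi$ for some $\Phi$ holomorphic in $\BB_1$, real at real points, with $|\Phi-p|\le\eps$ in $\BB_1$.
\end{itemize}
It is \emph{$\eps$-flat at scale $t$} if $t^{-2}u(t\,\cdot)$ is $\eps$-flat.
\end{definition}

Fix an inner radius $\sigma\in(0,1/4]$, and let $\mu_0$ and $\mu_1$ be the restrictions of $\mu$ to $B_\sigma$ and $B_1\setminus B_\sigma$. Set
\[
\tilde u:=u-\Gamma*\mu_0+x_n\,\de_n(\Gamma*\mu_0)(0),\qquad I(t,m):=t^{-n}\int_{B_t\setminus B_\sigma}\Big(\frac t{|y|}\Big)^{m+n-2}d\mu(y).
\]
The function $\tilde u$ is analytic in $B_\sigma$, and $\de_n\tilde u(0)=0$. In all cases below we will have $\de_{nn}\tilde u(0)>0$. We can then define analytic germs $G$ and $F$ by
\[
G(0)=0,\qquad\de_n\tilde u(x',G(x'))=0,\qquad F(x'):=\tilde u(x',G(x')).
\]
These constructions commute with the rescaling $u\mapsto t^{-2}u(t\,\cdot)$, $\sigma\mapsto\sigma/t$.

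\begin{lemma}\label{lem:double}
Let $\delta\in(0,1/100)$, let $\eps$ be small depending on $\delta$, and let $m$ be large depending on $\delta,\eps$. Suppose that $u$ is $\eps$-flat and that
\[
I(1,m)\le\eps,\qquad\mu(B_\sigma)\le\sigma^m,\qquad\max_{|x'|=1}|F_j|\le2^{-m}\quad\text{for }j\le2m.
\]
Then:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $I(1-8\delta,2m-2)\le\eps$;
\item $\min_{|x_n|\le1/4}u(x',x_n)\le2^{-m/(2n)}$ for all $|x'|\le1/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\tilde u=H+\Gamma*\mu_1$. By \eqref{eq:pot}, $H-\Phi$ is harmonic and $O(\eps^{1/n})$ in $B_1$. Let $P:=\sum_{j\le m}\tilde u_j$ and $\delta':=\delta/(8n)$.

\textbf{Step 1: the center manifold.} For $j\le m$ we have $\int|y|^{2-n-j}d\mu_1\le\eps$. So \eqref{eq:taylor} gives $|(\tilde u-p)_j|\le C(j+1)^{n+1}\eps^{1/n}$ on $\de B_1$. Hence $P-p$ and its first two derivatives are bounded by $C_\delta\eps^{1/n}$ in $\BB_{1-\delta}$.

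For $z'\in\BB'_{1-2\delta}$, the contraction principle gives a unique solution $z_n=g(z')$ of $\de_nP(z',z_n)=0$ with $|z_n|\le\delta$. The function $g$ is holomorphic and real at real points. It satisfies $g(0)=0$ and $|\nabla g|\le C_\delta\eps^{1/n}\le\delta'$. Since $\de_n(\tilde u-P)=O(|x|^m)$, we have $G-g=O(|x'|^m)$. As $G(x')$ is a critical point of $\tilde u(x',\cdot)$, it follows that
\begin{equation}\label{eq:double}
\tilde u(x',g(x'))=F(x')+O(|x'|^{2m}).
\end{equation}

\textbf{Step 2: the contact set is exponentially close to the graph of $g$.} We claim that, for $\sigma\le t\le1$,
\begin{equation}\label{eq:close}
|u-P|+|\nabla(u-P)|\le C_\delta t^{m/n}\qquad\text{in }\overline{B_{(1-\delta)t}}.
\end{equation}
By \eqref{eq:pot}, $u-\tilde u$ satisfies this bound. So does the potential of the part of $\mu_1$ in $B_t$, whose mass is at most $t^m$. Three contributions remain:
\begin{itemize}
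\item the Taylor terms of degree $j\le m$ of that potential;
\item the terms of degree $j>m$ of the potential of the part of $\mu_1$ outside $B_t$;
\item the terms of degree $j>m$ of $H$.
\end{itemize}
In the first two cases $|y|^{-j}\le t^{m-j}|y|^{-m}$ on the relevant set. By \eqref{eq:taylor}, each of the three sums is bounded, with its gradient, by $Ct^{m-1}\sum_j(j+1)^{n+1}(1-\delta)^{j-1}$. This proves \eqref{eq:close}.

Let $y$ be a contact point with $\sigma\le|y|<1-4\delta$. Use \eqref{eq:close} with $t=|y|/(1-\delta)$. Since $\de_nu(y)=0$ and $\de_{nn}P\ge1/2$, we get
\begin{equation}\label{eq:strip}
|y_n-g(y')|\le C_\delta(1-\delta)^{m/n}|y|.
\end{equation}
In particular $|y'|\ge|y|/2$.

\textbf{Step 3: positivity.} Let $l:=2m-2$. For $\psi$ analytic near $0$, let $\mathcal L(\psi)$ be the coefficient of $\rho^l$ in $\fint_{\mathbb S^{n-2}}\psi(\rho\omega,g(\rho\omega))\,d\omega$. Since $|(\rho\omega,g(\rho\omega))|_*\le(1+\delta')|\rho|$, Cauchy's estimate gives
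\begin{equation}\label{eq:cauchy}
|\mathcal L(\psi)|\le\Big(\frac{1+\delta'}t\Big)^l\sup_{\BB_t}|\psi|\qquad\text{for }t\le1-2\delta.
\end{equation}
Set $T(y):=\mathcal L(\Gamma(\cdot-y))$, and let $y$ be as in \eqref{eq:strip}. Lemma \ref{lem:kernel} with $\kappa=\delta$ gives $T(y',g(y'))\ge cl^{-1}|y'|^{2-n-l}$.

By \eqref{eq:taylor}, and \eqref{eq:cauchy} with $t=|y'|/(1+\delta')$, we have $|\nabla T|\le C_\delta(1+\delta')^{2l}|y'|^{1-n-l}$ on the vertical line through $y$. Moreover $(1+\delta')^{2l}(1-\delta)^{m/n}\le e^{-m\delta/(2n)}$. So for large $m$, \eqref{eq:strip} gives
\[
T(y)\ge\big(cl^{-1}-C_\delta e^{-m\delta/(2n)}\big)|y'|^{2-n-l}\ge\frac c{2l}|y|^{2-n-l}.
\]

\textbf{Step 4: conclusion.} By \eqref{eq:double}, $\mathcal L(\tilde u)$ is the spherical mean of $F_l$, so $|\mathcal L(\tilde u)|\le1$. The function
\[
\tilde u-\Gamma*(\mu\chi_{B_{1-4\delta}\setminus B_\sigma})=H+\Gamma*(\mu\chi_{B_1\setminus B_{1-4\delta}})
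\]
is holomorphic and bounded by $C_\delta$ in $\BB_{1-5\delta}$. Apply $\mathcal L$ and use \eqref{eq:cauchy}:
\[
\frac c{2l}\int_{B_{1-4\delta}\setminus B_\sigma}|y|^{2-n-l}\,d\mu\le\int_{B_{1-4\delta}\setminus B_\sigma}T\,d\mu\le C_\delta(1-6\delta)^{-l}.
\]
Hence $I(1-8\delta,l)\le C_\delta\,l\big(\frac{1-8\delta}{1-6\delta}\big)^l$, which proves (i) for large $m$.

The function $P(z',g(z'))$ is bounded by $1$ in $\BB'_{1-2\delta}$. By \eqref{eq:double}, its Taylor terms of degree at most $m$ are those of $F$. Summing its series, we find $|P(x',g(x'))|\le C2^{-m}$ for $|x'|\le1/3$. Now (ii) follows from \eqref{eq:close} with $t=1/2$.
\end{proof}

\subsection{Propagation of smallness}
\begin{proposition}\label{prop:three}
For every $M\ge2$ there are $\eps>0$ and $m_0$ as follows. Let $m_0\le m\le k\le Mm$ be integers and $\sigma\in(0,1/8]$. Suppose that $u$ is $\eps$-flat at every scale in $[\sigma,1]$, and that
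\begin{enumerate}[label={\upshape(\alph*)}]
\item $\mu(B_t)\le t^m$ for $\sigma\le t\le1$;
\item $\mu(B_\sigma)+\sup_{|x'|<\sigma/2}\min_{|x_n|\le\sigma/4}u\le\sigma^{30nk}$.
\end{enumerate}
Then
\[
\mu(B_t)\le2^{-n}(2t)^k\quad\text{for }\sigma\le t\le\tfrac12,\qquad\min_{|x_n|\le1/4}u(x',x_n)\le2^{-k/(2n)}\quad\text{for }|x'|\le\tfrac14.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: the coefficients of $F$.} By flatness at scale $\sigma$ and \eqref{eq:taylor}, the function $\sigma^{-2}\tilde u(\sigma\,\cdot)-p$ is $O(\eps^{1/n})$, with two derivatives, in $\BB_{3/4}$. As in Step 1 above, $G$ and $F$ extend holomorphically to $\BB'_{\sigma/2}$, with $|F|\le1$. At real points $F(x')=\min_{|x_n|\le\sigma/4}\tilde u(x',x_n)$, by convexity. So (b) and \eqref{eq:pot} give $|F|\le C\sigma^{30k}$ in $B'_{\sigma/2}$.

Apply the two-constants theorem to $\zeta\mapsto F(\zeta\omega)$, $\omega\in\mathbb S^{n-2}$, in the two halves of the disc $|\zeta|<\sigma/2$. It gives $|F(\zeta\omega)|\le C\sigma^{10k}$ for $|\zeta|\le\sigma/4$. By Cauchy's estimates,
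\begin{equation}\label{eq:Fj}
\max_{|x'|=1}|F_j|\le C(4/\sigma)^j\sigma^{10k}\le C\sigma^{2k}\qquad\text{for }j\le4k.
\end{equation}

\textbf{Step 2: iteration.} Choose $J$ with $(3/2)^J\ge2M$, and then $\delta\in(0,1/100)$ with $(1-8\delta)^{J+1}\ge3/4$. Take $\eps$ as in Lemma \ref{lem:double}. Set
\[
t_i:=(1-8\delta)^{i+1},\qquad l_0:=m-n,\qquad l_{i+1}:=2l_i-2.
\]
Let $i_*$ be the first index with $l_{i_*}\ge k$. For $m_0$ large, $i_*\le J$ and $l_{i_*}\le2k$.

By (a), $\int|y|^{2-m}d\mu_1\le m$. Hence $I(t_0,l_0)\le m\,t_0^{m-n-2}\le\eps$. By (b) and \eqref{eq:Fj}, the other hypotheses of Lemma \ref{lem:double} hold for $t_i^{-2}u(t_i\,\cdot)$ with exponent $l_i$, for all $i\le i_*$. Part (i) of that lemma gives inductively $I(t_{i_*},l_{i_*})\le\eps$. Therefore
\[
\mu(B_t)\le\sigma^{30nk}+(4t/3)^k\le2^{-n}(2t)^k\qquad\text{for }\sigma\le t\le\tfrac12.
\]
Part (ii), applied at step $i_*$, gives the second conclusion.
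\end{proof}

\section{The geometry of \texorpdfstring{$\Sigma^\infty$}{the set of infinite order points}}\label{sec:geometry}
\subsection{Setup}
Assume that we are in case (a) of Theorem \ref{thm:FZ}. By the Cauchy--Kovalevskaya theorem, $f=\Delta\Phi$ near $0$ with $\Phi=p+O(|x|^3)$ analytic. We dilate so that $u$ is defined in $B_2$. Restrict $\mu$ to $Z:=\overline{B'_1}\times[-1,1]$, and set
\[
\varphi(x'):=\min_{|x_n|\le1}u(x',x_n),\qquad\omega(x',t):=\mu\big(B'_t(x')\times\R\big)+\sup_{B'_t(x')\cap B'_1}\varphi .
\]
Call $y\in Z$ a \emph{valley point} if $u(y)=\varphi(y')$. All contact points in $Z$ are valley points.

If $u=A^2/2+O(|x|^k)$, then $\varphi=O(|x'|^k)$, and $|A|=O(|x|^{k/2})$ on the contact set. So $\omega(0,t)=O(t^k)$ for every $k$. Given any $\eps_1\in(0,2^{-20n})$, a further dilation ensures that
\begin{equation}\label{eq:setup}
|u-p|\le\eps_1\text{ in }B_2,\quad|D^2(\Phi-p)|\le\eps_1\text{ in }\BB_2,\quad\omega(0,t)\le\eps_1\min\{t,1\}^{2n}\text{ for }t>0.
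\end{equation}
We will prove that $\omega(0,t)=0$ for small $t$. Suppose not. Then
\[
\Psi(t):=-\log\omega(0,t)
\]
is finite, non-increasing, and at least $\log(1/\eps_1)$.

\begin{lemma}\label{lem:valley}
For every $\eps>0$, the following holds if $\eps_1$ is small. Let $x$ be a valley point with $|x'|\le1/8$, let $\varrho\le1/8$, and suppose that $\omega(x',t)\le t^{2n}$ for all $t\ge\varrho$. Then, for every $t\in[\varrho,1/8]$, the function $u(x+\cdot)$ is $\eps$-flat at scale $t$, and all valley points $y$ with $|y'-x'|\le t$ satisfy $|y_n-x_n|\le t/4$.
\end{lemma}
\begin{proof}
Here $o(1)$ denotes quantities that tend to $0$ with $\eps_1$. Valley points have $y_n=o(1)$, and so $\de_nu(y)=0$. The function $u-\Gamma*\mu-\Phi$ is harmonic and $o(1)$ in $B_1$. Hence $D^2(u-\Gamma*\mu-p)=o(1)$ in $B_{1/2}$.

For $t\ge\varrho$ we have $\omega(x',t)\le\min\{\eps_1,t^{2n}\}\le\eps_1^{1/4}t^{n+2}$. Let $y\in B_{1/2}$ and $t:=\max\{|y-x|,\varrho\}$. Then
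\[
|\nabla\Gamma*\mu(y)-\nabla\Gamma*\mu(x)|\le C\mu(B_{2t}(x))^{1/n}+Ct\int_{|z-x|\ge2t}\frac{d\mu(z)}{|z-x|^n}=o(1)t.
\]
Consequently
\[
\nabla u(y)-\nabla u(x)=(y_n-x_n)e_n+o(1)\max\{|y-x|,\varrho\}.
\]
The last component of this identity gives the claim about valley points. Since $u\ge0$ and $u(x)=o(1)\varrho^2$, integration along horizontal segments of length $\varrho$ gives $|\nabla u(x)|=o(1)\varrho$. Integrating once more, $u(x+\cdot)=p+o(1)t^2$ in $B_t$ for $t\in[\varrho,1/8]$. The other conditions are immediate, after subtracting from $\Phi$ its affine part at $x$.
\end{proof}

\begin{lemma}\label{lem:radial}
There is a dimensional integer $D\ge2$ such that, for every integer $M\ge2$, the following holds if $\eps_1$ is small. Let $0<\varrho\le2^{-9}$ and $\varrho\le t\le1/8$, and suppose that
\begin{equation}\label{eq:H}
\Psi(t+64\tau)\ge2n\log(1/\tau)\qquad\text{for all }\tau\ge\varrho.
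\end{equation}
Then
\[
\min\{M\Psi(t+64\varrho),\Psi(t)\}\le D\,\Psi(t+\varrho).
\]
\end{lemma}
\begin{proof}
Put $a:=\Psi(t+64\varrho)$ and $b:=\Psi(t)\ge a$. Let $x$ be a valley point with $|x'|\le t-\varrho$. By \eqref{eq:H}, Lemma \ref{lem:valley} applies at $x$. We have $\omega(x',64\varrho)\le e^{-a}$, $\omega(x',\varrho)\le e^{-b}$ and $\varrho^{-n}\le e^{a/2}$.

Rescale $u$ around $x$ by the factor $64\varrho$. With $\sigma=1/64$, the rescaled solution satisfies (a) and (b) of Proposition \ref{prop:three} for
\[
m:=\Big\lfloor\frac a{2\log64}\Big\rfloor,\qquad k:=\min\Big\{Mm,\Big\lfloor\frac b{60n\log64}\Big\rfloor\Big\}.
\]
Note that $m\ge m_0$ for $\eps_1$ small. By Lemma \ref{lem:valley}, the contact points above $B'_{8\varrho}(x')$ lie in $B_{16\varrho}(x)$. So if $k\ge m$, the proposition gives $\omega(x',8\varrho)\le e^{-ck}$. If $k<m$, the same bound follows from $\omega(x',8\varrho)\le e^{-a}$.

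We can cover $B'_{t+\varrho}$ by $C\varrho^{-n}$ such balls $B'_{8\varrho}(x')$. Therefore
\[
\Psi(t+\varrho)\ge c\min\{Ma,b\}-C\log(1/\varrho).
\]
Since $\log(1/\varrho)\le a\le\Psi(t+\varrho)$, the lemma follows.
\end{proof}

\subsection{Unique continuation}
\begin{proposition}\label{prop:UC}
We have $\omega(0,t)=0$ for all small $t$.
\end{proposition}
\begin{proof}
We continue to suppose the contrary. Fix $M:=D^{72}$, and take $\eps_1$ small accordingly.

\textbf{Step 1: fast decay.} We claim that there are $r,c>0$ with
\begin{equation}\label{eq:fast}
\Psi(2^{-j}r/8)\ge cM^j\qquad\text{for all }j\ge0.
\end{equation}
By Lemma \ref{lem:valley}, $u$ is $\eps$-flat at every scale in $(0,1/8]$. Choose $r\le1/8$ so small that $\mu(B_t)\le t^{m_0}$ for $t\le r$. For any fixed $k$ and any fixed rescaling of $u$, hypothesis (b) of Proposition \ref{prop:three} holds for all small $\sigma$, because $\omega(0,\cdot)$ vanishes to infinite order.

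So if a rescaling of $u$ satisfies (a) for all $t\le1$ with exponent $m\ge m_0$, then its rescaling by $1/2$ satisfies (a) for all $t\le1$ with exponent $Mm$. By induction, the rescaling by $2^{-j}r$ satisfies (a) with exponent $M^jm_0$. The two conclusions of Proposition \ref{prop:three} now give \eqref{eq:fast}.

\textbf{Step 2: an interval of slow variation.} We use the selection argument of Borel's growth lemma. Put
\[
\varrho_j:=2^{-j-12},\qquad t_j:=\tfrac1{16}+256\varrho_j,
\]
so that $t_0=1/8$ and $t_j-t_{j+1}=128\varrho_j$. Since $\Psi(1/16)<\infty$, there is a first $j$ with $\Psi(t_{j+1})\le2\Psi(t_j)$. Set $\varrho:=\varrho_j$ and $t_*:=t_{j+1}$.

We check \eqref{eq:H} for $t=t_*$, and hence for all $t\le t_*$. If $\varrho_i/2<\tau\le\varrho_i$ with $i\le j$, then $t_*+64\tau\le t_i$, and by \eqref{eq:setup}
\[
\Psi(t_i)\ge2^i\Psi(t_0)\ge2^i\cdot2n\log2^{13}\ge2n\log(2/\varrho_i).
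\]
If $\tau>\varrho_0$, then $t_*+64\tau\le576\tau$, and \eqref{eq:H} follows directly from \eqref{eq:setup}.

\textbf{Step 3: moving inwards.} Let $a_i:=\Psi(i\varrho)$ and $i_*:=t_*/\varrho\in\mathbb N$. We claim that $a_i\le Da_{i+1}$ for $1\le i<i_*+128$. For $i\ge i_*$ this follows from $a_{i_*}\le2a_{i_*+128}$. Let $i<i_*$, and assume the claim for all larger indices. Then $Da_{i+1}\le D^{64}a_{i+64}<Ma_{i+64}$. Lemma \ref{lem:radial} with $t=i\varrho$ therefore forces $a_i\le Da_{i+1}$. In particular,
\[
\Psi(\varrho)\le D^{64}\Psi(65\varrho).
\]

\textbf{Step 4: concentric balls.} We claim that $\Psi(\tau)\le D\Psi(2\tau)$ for $\tau=2^{-i}\varrho$, $i\ge1$. Assume this for all larger such $\tau$. If $128\tau\le\varrho$, then $\Psi(2\tau)\le D^6\Psi(128\tau)$. Otherwise $\Psi(2\tau)\le D^6\Psi(\varrho)\le D^{70}\Psi(65\varrho)$. In both cases $D\Psi(2\tau)<M\Psi(65\tau)$.

Apply Lemma \ref{lem:radial} with both radii equal to $\tau$; its hypothesis \eqref{eq:H} follows from \eqref{eq:setup}. This proves the claim. Hence $\Psi(2^{-i}\varrho)\le D^i\Psi(\varrho)$ for all $i$. Since $D<M$, this contradicts \eqref{eq:fast}.
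\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Let $0\in\Sigma^\infty$, and normalize so that $f(0)=1$ and $p_{2,0}=p$. After adding variables if necessary, Proposition \ref{prop:UC} shows that $\mu$ and $\varphi$ vanish near $0$. So $\Delta u=f$ near $0$, and $u$ is analytic there. Since $\de_{nn}u(0)=1$, the set $\{\de_nu=0\}$ is locally an analytic graph. It consists of the valley points, and since $\varphi=0$ it coincides with $\{u=0\}$.

All points of this graph are singular. By Theorem \ref{thm:smooth}, $\Sigma^\infty$ is dense in it, and $\Sigma^\infty$ is closed. This proves (i). In particular $\Sigma^\infty$ is open in $\Sigma$, so $\Sigma\setminus\Sigma^\infty$ is closed in $B_1$. Applying Theorem \ref{thm:smooth} to its compact subsets gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
If $\Sigma^\infty\ne\emptyset$, then each of its components is a compact hypersurface without boundary. By the Jordan--Brouwer theorem it bounds an open set $\Omega\Subset B_1$. The function $u\ge0$ is subharmonic and vanishes on $\de\Omega$, so $u\equiv0$ in $\Omega$. This contradicts Theorem \ref{thm:analytic}(i). Hence $\Sigma^\infty=\emptyset$, and Theorem \ref{thm:smooth} applies with $\mathcal K=\Sigma$.
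\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:kernel}}\label{app:kernel}
By scaling we may assume that $y'=e$ is a unit vector. Write $\eps=\eps_\kappa$ and $s:=(n-2)/2$, which is a positive integer. Using the bilinear product on $\C^{n-1}$, set
\[
Q_0(z):=(z-e)\cdot(z-e),\qquad Q(z):=Q_0(z)+(g(z)-g(e))^2 .
\]
Let $\mathcal M_0(\rho)$ and $\mathcal M(\rho)$ be the means of $Q_0^{-s}(\rho\omega)$ and $Q^{-s}(\rho\omega)$ over $\mathbb S^{n-2}$. We must bound the even coefficients of $\mathcal M$ from below.

\textbf{Step 1: the flat case.} In $\R^{n-1}$ we have $\Delta^j|x|^{-2s}=4^j(s)_j(\frac12)_j|x|^{-2s-2j}$, where $(a)_j$ is the rising factorial. By Pizzetti's formula, the coefficient of $\rho^{2j}$ in $\mathcal M_0$ is
\[
\frac{(s)_j(\frac12)_j}{j!\,(s+\frac12)_j}\ge\frac cj .
\]
It therefore suffices to show that the coefficient of $\rho^l$ in $\mathcal M-\mathcal M_0$ is at most $C_\kappa\eps^2/l$ in absolute value.

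\textbf{Step 2: deformation of the contour.} Write $\omega=e\cos\vartheta+\eta\sin\vartheta$, with $\eta\perp e$ a unit vector. The mean over $\mathbb S^{n-2}$ becomes a constant times $\int d\eta\int_0^\pi(\cdot)\sin^{n-3}\vartheta\,d\vartheta$. For small $\rho$, Cauchy's theorem lets us replace $[0,\pi]$ by the path
\[
\vartheta=t-i\kappa\sin t,\qquad0\le t\le\pi.
\]
We estimate the integrands on this path for all $\rho=e^{\tau+i\psi}$ with $0\le\psi\le\pi$ and $\tau<\frac\kappa2\sin\psi$. The point $z=\rho(e\cos\vartheta+\eta\sin\vartheta)$ has $|z|_*=|\rho|e^{|\operatorname{Im}\vartheta|}\le e^{3\kappa/2}$, so it lies in the domain of $g$. With $a_\pm:=1-\rho e^{\pm i\vartheta}$ we have
\[
Q_0(z)=a_+a_-,\qquad|z-e|^2=\tfrac12(|a_+|^2+|a_-|^2).
\]
We claim that
\begin{equation}\label{eq:contour}
|Q_0(z)|\ge c\kappa|z-e|^2,\qquad|z-e|\ge c\big(|1-\rho^2|+\sin t\big).
\end{equation}
This is clear for $|\rho|\le1/2$, so let $|\rho|\ge1/2$. The substitution $(\psi,t)\mapsto(\pi-\psi,\pi-t)$ preserves all the quantities in \eqref{eq:contour}, so we may assume $\psi+t\le\pi$. Then, up to absolute constants,
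\[
|a_+|\simeq|\tau+\kappa\sin t|+\psi+t\simeq|\tau|+\psi+t,\qquad|a_-|\simeq|\tau-\kappa\sin t|+|\psi-t|.
\]
Since $\kappa\sin t-\tau\ge\frac\kappa2\sin\psi-\kappa|\psi-t|$, we get $|a_-|\ge c(\kappa\sin\psi+|\psi-t|)$. Hence $|a_-|$ also controls $\kappa\sin t$ and $|\tau|$. As $\min\{\psi,t\}\le\pi/2$, it follows that $c\kappa|a_+|\le|a_-|\le C|a_+|$. Together with $|a_+|\ge c(|1-\rho^2|+\sin t)$, this proves \eqref{eq:contour}.

\textbf{Step 3: holomorphic extension.} By convexity of the Lie ball, $|g(z)-g(e)|\le\eps|z-e|$. For $\eps$ small, \eqref{eq:contour} gives $|Q|\ge c\kappa|z-e|^2$ and
\[
|\de_\rho(Q^{-s}-Q_0^{-s})|\le C_\kappa\eps^2|z-e|^{1-n}.
\]
So the deformed integrals are holomorphic near every $\rho$ considered in Step 2. They agree with $\mathcal M$ and $\mathcal M_0$ near $0$, and are therefore real on $(-1,1)$. By Schwarz reflection, $\mathcal M$ and $\mathcal M_0$ extend holomorphically to
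\[
\mathcal D:=\big\{|\rho|<e^{\frac\kappa2|\sin\arg\rho|}\big\}.
\]
Since $|\sin\vartheta|\le C\sin t$, in $\mathcal D$ we have
\[
|(\mathcal M-\mathcal M_0)'(\rho)|\le C_\kappa\eps^2\int_0^\pi\frac{\sin^{n-3}t\,dt}{(|1-\rho^2|+\sin t)^{n-1}}\le\frac{C_\kappa\eps^2}{|1-\rho^2|}.
\]

\textbf{Step 4: the coefficients.} As in singularity analysis \cite{FO}, we apply Cauchy's formula on the curve $\rho=\exp(\frac\kappa2|\sin\psi|-\frac1l+i\psi)$, which lies in $\mathcal D$. On this curve $|1-\rho^2|\ge c/l$. So the coefficient of $\rho^{l-1}$ in $(\mathcal M-\mathcal M_0)'$ is bounded by
\[
C_\kappa\eps^2\,l\int_0^{2\pi}e^{-l\kappa|\sin\psi|/2}\,d\psi\le C_\kappa\eps^2 .
\]
Dividing by $l$ gives the bound required in Step 1.\qed

\begin{thebibliography}{99}
\bibitem{AC} I.~Athanasopoulos, L.~Caffarelli, \emph{Optimal regularity of lower dimensional obstacle problems}, Zap. Nauchn. Sem. POMI 310 (2004), 49--66.
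\bibitem{ACS} I.~Athanasopoulos, L.~Caffarelli, S.~Salsa, \emph{The structure of the free boundary for lower dimensional obstacle problems}, Amer. J. Math. 130 (2008), 485--498.
\bibitem{AT} J.~Azzam, X.~Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015), 1371--1412.
\bibitem{C77} L.~Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977), 155--184.
\bibitem{C98} L.~Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.
\bibitem{CSV} M.~Colombo, L.~Spolaor, B.~Velichkov, \emph{Direct epiperimetric inequalities for the thin obstacle problem and applications}, Comm. Pure Appl. Math. 73 (2020), 384--420.
\bibitem{DMSV} C.~De Lellis, A.~Marchese, E.~Spadaro, D.~Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. 93 (2018), 737--779.
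\bibitem{FSV} L.~Ferreri, L.~Spolaor, B.~Velichkov, \emph{Fine structure of the two-phase Bernoulli free boundaries in 2D}, arXiv:2604.23843.
\bibitem{FRS} A.~Figalli, X.~Ros-Oton, J.~Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.
\bibitem{FS} A.~Figalli, J.~Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019), 311--366.
\bibitem{FO} P.~Flajolet, A.~Odlyzko, \emph{Singularity analysis of generating functions}, SIAM J. Discrete Math. 3 (1990), 216--240.
\bibitem{FoSp} M.~Focardi, E.~Spadaro, \emph{On the measure and the structure of the free boundary of the lower dimensional obstacle problem}, Arch. Ration. Mech. Anal. 230 (2018), 125--184.
\bibitem{FZ} F.~Franceschini, W.~Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, arXiv:2102.00923.
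\bibitem{GP} N.~Garofalo, A.~Petrosyan, \emph{Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem}, Invent. Math. 177 (2009), 415--461.
\bibitem{Kim} S.~Kim, \emph{Generic regularity for the classical obstacle problem in dimension five}, arXiv:2611.39276.
\bibitem{KN} D.~Kinderlehrer, L.~Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa 4 (1977), 373--391.
\bibitem{Mon} R.~Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003), 359--389.
\bibitem{Mor} M.~Morimoto, \emph{Analytic functionals on the sphere}, Transl. Math. Monogr. 178, Amer. Math. Soc., 1998.
\bibitem{NV} A.~Naber, D.~Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017), 131--227.
\bibitem{Sak91} M.~Sakai, \emph{Regularity of a boundary having a Schwarz function}, Acta Math. 166 (1991), 263--297.
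\bibitem{Sak93} M.~Sakai, \emph{Regularity of free boundaries in two dimensions}, Ann. Scuola Norm. Sup. Pisa 20 (1993), 323--339.
\bibitem{SY} O.~Savin, H.~Yu, \emph{On the fine regularity of the singular set in the nonlinear obstacle problem}, arXiv:2101.11759.
\bibitem{Sch} D.~Schaeffer, \emph{Some examples of singularities in a free boundary}, Ann. Scuola Norm. Sup. Pisa 4 (1977), 133--144.
\end{thebibliography}
\end{document}
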